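\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ball}{\mathbb B}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hd}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}

\title[Exotic Sobolev homeomorphisms]{Exotic Sobolev homeomorphisms and the Ball--Evans problem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a homeomorphism of the four-dimensional cube which belongs, together with its inverse, to $W^{1,p}$ for all $p<4$, and which is not a limit of diffeomorphisms even in $W^{1,2}$. To this end we prove that every homeomorphism between closed smooth $4$-manifolds is a uniform limit of homeomorphisms with this regularity. The last result is sharp: there are homeomorphic closed smooth $4$-manifolds with no homeomorphism of class $W^{1,4}$ from the first onto the second.
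\end{abstract}

\maketitle

\section{Introduction}

Convolution approximates a mapping $\Phi\in W^{1,p}(\Omega,\R^n)$, $\Omega\subset\R^n$, $1\le p<\infty$, by smooth mappings, but it does not preserve injectivity. Since deformations in nonlinear elasticity have to be injective, Ball \cite{Ball} raised the following question, which he attributed to Evans. Homeomorphisms and diffeomorphisms $\Omega\to\R^n$ are always understood as maps onto their images.

\smallskip\noindent
{\sc Question 1.}
{\em Is every homeomorphism of class $W^{1,p}(\Omega,\R^n)$ a limit, in $W^{1,p}$, of diffeomorphisms or of piecewise affine homeomorphisms?}
\smallskip

For $n=2$ the answer is yes, by Iwaniec, Kovalev and Onninen \cite{IKO} when $p>1$ and by Hencl and Pratelli \cite{HP} when $p=1$. A positive answer for $n=3$ is given in the recent preprints \cite{OAI}.

For $n\ge4$ counterexamples have come from Haj\l asz's questions on the sign of the Jacobian. Goldstein and Haj\l asz \cite{GH} showed that a sense preserving homeomorphism of a cube may have approximate Jacobian $-1$ a.e. Sobolev homeomorphisms whose Jacobian takes both signs were found by Hencl and Vejnar \cite{HV} for $p=1$, and by Campbell, Hencl and Tengvall \cite{CHT} for $p<[n/2]$. Such maps are not strong limits of diffeomorphisms. This method cannot be pushed much further, because Hencl and Mal\'y \cite{HM} proved that the Jacobian does not change sign when $p>[n/2]$. Accordingly, Hencl \cite[Open problem 3]{Hencl} asked:

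\smallskip\noindent
{\sc Question 2.}
{\em Is there a counterexample to Question~1 with $p\ge[n/2]$?}
\smallskip

Topology suggests another obstruction. For $n\neq4$ the obstructions to \emph{uniform} approximation of a homeomorphism are global and vanish on a cube (see the references in \cite{Hencl}). For $n=4$ there are local ones, caused by exotic smooth structures. However, the homeomorphisms that exhibit them are produced by Freedman's theory \cite{Freedman,FQ}, which gives no information on derivatives, and the known results say that they cannot be very regular. Scharlemann and Siebenmann \cite{SS} proved that a $C^\infty$ homeomorphism between open $4$-manifolds is isotopic to a piecewise linear one. Donaldson and Sullivan \cite{DS} proved that homeomorphic closed smooth $4$-manifolds need not be quasiconformally equivalent, whereas in all other dimensions homeomorphic manifolds are bi-Lipschitz equivalent \cite{Sullivan}. This leads to one more question.

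\smallskip\noindent
{\sc Question 3.}
{\em For which $p$ are any two homeomorphic closed smooth $4$-manifolds homeomorphic by a map of class $W^{1,p}$?}
\smallskip

We answer Questions 2 and 3. The answer to Question~2 is positive, with $n=4$ and every $2\le p<4$.

\begin{theorem}\label{main}
There is a homeomorphism $\Phi$ of the cube $Q=[0,1]^4$ onto itself such that
\begin{itemize}
\item[(a)] $\Phi=\id$ near $\partial Q$,
\item[(b)] $\Phi$ and $\Phi^{-1}$ belong to $W^{1,p}$ for all $p<4$,
\item[(c)] no sequence of diffeomorphisms or piecewise affine homeomorphisms $\Phi_k:(0,1)^4\to\R^4$ converges to $\Phi$ in $W^{1,2}_{\rm loc}$,
\item[(d)] if such a sequence converges to $\Phi$ in $L^1_{\rm loc}$, then $\int|D\Phi_k|^p\to\infty$ for every $p>2$.
\end{itemize}
\end{theorem}

Together with \cite{CHT}, this gives a negative answer to Question~1 in $\R^4$ for all $1\le p<4$. The sign of the Jacobian plays no role here. Since we may take $p>3$, the map $\Phi$ is differentiable a.e.\ and $J_\Phi\ge0$ a.e., see \cite{HK}. By (d), for $p>2$ it is not even a weak limit of diffeomorphisms.

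Theorem~\ref{main} is derived from a general approximation theorem. Manifolds $M,N$ will be smooth, without boundary, and equipped with complete Riemannian metrics. For homeomorphisms $f,g:M\to N$ we put, as in \cite{GH},
$$
d(f,g)=\sup_M\dist(f,g)+\sup_N\dist(f^{-1},g^{-1}),
$$
and we write $\Sing f$ for the closed set of points at which $f$ is not a local $C^\infty$-diffeomorphism.

\begin{theorem}\label{approx}
Let $f:M\to N$ be a homeomorphism of smooth $4$-manifolds such that $\Sing f$ is compact; this is automatic if $M$ is closed. For every $\eps>0$ and every open set $O\supset\Sing f$ there is a homeomorphism $\Phi:M\to N$ such that
\begin{itemize}
\item[(a)] $d(f,\Phi)<\eps$, and $\Phi=f$ outside a compact subset of $O$,
\item[(b)] $\Phi$ and $\Phi^{-1}$ belong to $W^{1,p}_{\rm loc}$ for all $p<4$.
\end{itemize}
\end{theorem}

The range of exponents cannot be enlarged, even if nothing is required of the inverse. So the answer to Question~3 is: exactly for $p<4$.

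\begin{theorem}\label{rigid}
The manifolds $M=K3\#\overline{\CP}{}^2$ and $N=3\CP^2\#20\overline{\CP}{}^2$ are homeomorphic, but no homeomorphism $M\to N$ belongs to $W^{1,4}$. In particular, none is Lipschitz.
\end{theorem}

Quasiconformal maps belong to $W^{1,4}$, so Theorem~\ref{rigid} contains the theorem of Donaldson and Sullivan quoted above, and shows that the bound on the distortion is not needed in it. The proof uses gauge theory only for smooth metrics. The same threshold appears in a boundary value problem in Euclidean space.

\begin{corollary}\label{cork}
There are a bounded contractible domain $\Omega\subset\R^4$ with smooth boundary and a diffeomorphism $\tau$ of $\partial\Omega$ such that $\tau$ extends to a homeomorphism of $\overline\Omega$ of class $W^{1,p}(\Omega,\R^4)$ if and only if $p<4$.
\end{corollary}

Here is the idea behind Theorem~\ref{approx}. However complicated a map is on a smooth ball in the source, its $p$-energy there becomes small when the ball is shrunk, provided that $p<4$. The same is true on the preimage of a smooth ball in the target, when that ball is shrunk. One operation is a precomposition and the other a postcomposition, so they do not interfere. The main point (Proposition~\ref{two}) is that after a small perturbation the singular set of \emph{any} homeomorphism of $4$-manifolds is covered by one family of disjoint smooth balls in the source and the preimage of one such family in the target. We deduce this from Quinn's topological transversality theorem \cite{Quinn88}. The closest earlier statement we know is Quinn's theorem \cite[\S2.2]{Quinn82} that a homeomorphism of $4$-manifolds can be smoothed off a standard singular set.

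Our results leave Question~1 open for $n=4$, $p\ge4$, and they say nothing about $n\ge5$.

Section~\ref{basic} describes the shrinking maps, and Section~\ref{tools} contains the topological part of the argument. Theorem~\ref{approx} is proved in Section~\ref{sapprox}, Theorem~\ref{main} in Section~\ref{smain}, and Theorem~\ref{rigid} with Corollary~\ref{cork} in Section~\ref{srigid}. Three lemmas of a classical nature are proved in the Appendix.

Smooth means $C^\infty$, and ``near $K$'' means ``in some neighborhood of $K$''. Open metric balls are denoted by $\Ball(x,r)$, the operator norm of a derivative by $|Df|$, and the two-dimensional Hausdorff measure by $\Hd^2$. Sobolev classes of continuous maps between manifolds are defined in charts. Piecewise affine maps are locally finite. Isotopies start at the identity. A homeomorphism or an isotopy is \emph{arbitrarily small} if it can be chosen to move points by less than any prescribed positive number.

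\section{Basic construction}\label{basic}

A \emph{ball system} in a $4$-manifold is a union of finitely many pairwise disjoint, smoothly embedded, closed $4$-balls. Its \emph{mesh} is the largest of their diameters. For a diffeomorphism $\theta$ let
$$
w_p(\theta)(x)=|(D\theta(x))^{-1}|^p\,|J_\theta(x)|.
$$
By the chain rule and the change of variables formula,
\begin{equation}\label{weight}
\begin{gathered}
w_p(\theta\circ\theta')(x)\le w_p(\theta)(\theta'(x))\,w_p(\theta')(x),\\
\int_{\theta(O)}|D(g\circ\theta^{-1})|^p\le\int_O|Dg|^p\,w_p(\theta)
\end{gathered}
\end{equation}
for every smooth map $g$. The maps in the next lemma are inverse to smoothed versions of the radial cavitations of \cite{BallCav}. What matters is that the bounds are pointwise and do not depend on $t$.

\begin{lemma}\label{shrink}
Let $U$ be a ball system of mesh less than $\delta$ in an open subset $O$ of a $4$-manifold $M$. There are diffeomorphisms $\theta_t$ of $M$, $0<t\le1$, and constants $C$, $C_p$ independent of $t$, such that for $3\le p<4$
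\begin{itemize}
\item[(a)] $\theta_t=\id$ outside a fixed compact subset of $O$, and $\theta_t$ moves points by less than $\delta$,
\item[(b)] $|D\theta_t|\le C$ and $w_p(\theta_t)\le C_p$ on $M$,
\item[(c)] $|D\theta_t|\le Ct$ and $w_p(\theta_t)\le C_pt^{4-p}$ on $U$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge the balls slightly, keeping them disjoint, inside $O$, and of diameter less than $\delta$. Parametrize each enlarged ball by $\{|x|\le2\}$ so that the original one is $\{|x|\le1\}$. In these finitely many charts the metric is comparable to the Euclidean one, so we may compute with the latter.

Fix a smooth nondecreasing function $\lambda:[0,2]\to[0,1]$ which vanishes on $[0,1]$, equals $e^{-1/(r-1)}$ for $r$ slightly larger than $1$, and equals $1$ near $2$. Put
$$
\lambda_t=t+(1-t)\lambda,\qquad \theta_t(x)=\lambda_t(|x|)\,x
$$
in each chart, and $\theta_t=\id$ elsewhere. Then (a) holds, and so does (c), because $\theta_t(x)=tx$ for $|x|\le1$. The singular values of $D\theta_t$ are $\lambda_t$, taken three times, and $\lambda_t+r\lambda_t'$, where $r=|x|$. They are bounded uniformly in $t$. Since $\lambda\le\lambda_t\le1$ and $0\le\lambda_t'\le\lambda'$, for $r>1$ we have
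$$
w_p(\theta_t)=\lambda_t^{3-p}(\lambda_t+r\lambda_t')\le1+2\lambda^{3-p}\lambda'.
$$
For $r$ close to $1$ the function $\lambda^{3-p}\lambda'$ equals $(r-1)^{-2}e^{-(4-p)/(r-1)}$. Hence it is bounded, and (b) follows.
\end{proof}

\section{Tools}\label{tools}

The goal of this section is the following result.

\begin{proposition}\label{two}
Let $f:M\to N$ be a homeomorphism of smooth $4$-manifolds with $\Sing f$ compact, let $O\supset\Sing f$ be open, and let $\delta>0$. There are a homeomorphism $f':M\to N$ and ball systems $U\subset O$, $V\subset f(O)$ of mesh less than $\delta$, such that $d(f,f')<\delta$, $f'=f$ outside a compact subset of $O$, and
$$
\Sing f'\subset\inte U\cup(f')^{-1}(\inte V).
$$
\end{proposition}

A \emph{hypersurface} in a manifold $P$ will be a two-sided, locally flat submanifold of codimension one, without boundary, which is a closed subset of $P$. A \emph{bicollar} of a hypersurface $A$ is an open topological embedding $c$ of a neighborhood of $A\times\{0\}$ in $A\times\R$ into $P$, with $c(a,0)=a$.

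We need four facts from topology. The first is the uniqueness of smooth structures in dimension three, in its usual relative form. It is due to Moise, Bing and Munkres \cite{Moise,Bing,Munkres}; see also \cite{Hamilton}, and \cite{EK} for the passage from approximations to small isotopies.

\begin{theorem}\label{moise}
Let $h:P\to P'$ be a homeomorphism of smooth $3$-manifolds, let $D\subset P$ be compact, and let $W$ be a neighborhood of $D\cap\Sing h$. There is an arbitrarily small isotopy $\alpha_s$ of $P$, compactly supported in $W$, such that $D\cap\Sing(h\circ\alpha_1)=\emptyset$.
\end{theorem}

The next two are standard as well. Their proofs are recalled in the Appendix.

\begin{lemma}\label{collar}
Let $c,c'$ be bicollars of a hypersurface $A\subset P$ which determine the same positive side. Let $D\subset A$ be compact, let $W\subset P$ be open, and suppose that $c=c'$ near $(D\setminus W)\times\{0\}$. There is an arbitrarily small homeomorphism $\alpha$ of $P$, compactly supported in $W$ and fixing $A$ pointwise, such that $\alpha\circ c=c'$ near $D\times\{0\}$.
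\end{lemma}

\begin{lemma}\label{surface}
Let $Z$ be a hypersurface in a smooth $3$-manifold $P$ which is smooth outside a closed set $S$. Let $D\subset P$ be compact and let $W$ be a neighborhood of $D\cap S$. There is an arbitrarily small isotopy $\beta_s$ of $P$, compactly supported in $W$, such that $\beta_1(Z)$ is smooth near $D$.
\end{lemma}

The fourth fact is the only four-dimensional one. Let $X$ and $B$ be hypersurfaces in a $4$-manifold, and use a fixed bicollar of $B$ as coordinates. We say that $X$ is \emph{vertical} near a compact set $D\subset B$ if
\begin{equation}\label{vertical}
X\cap\big(B'\times(-\eta,\eta)\big)=Z\times(-\eta,\eta)
\end{equation}
for some open neighborhood $B'$ of $D$ in $B$, some hypersurface $Z$ in $B'$, and some $\eta>0$. This is transversality to the normal microbundle defined by the bicollar.

\begin{theorem}[{Quinn \cite{Quinn88}, \cite[\S9.5]{FQ}}]\label{quinn}
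Let $C\subset D\subset B$ be compact and let $X$ be vertical near $C$. For every neighborhood $W$ of $\overline{D\setminus C}$ there is an arbitrarily small homeomorphism $\gamma$ of the ambient manifold, compactly supported in $W$, such that $\gamma(X)$ is vertical near $D$.
\end{theorem}

The smallness of $\gamma$ is a formal consequence of the control on its support. Indeed, write $\overline{D\setminus C}$ as a union of four compact sets, each a finite disjoint union of compact pieces of small diameter, and apply the theorem four times, with supports in disjoint small neighborhoods of the pieces.

We can now prove the key lemma.

\begin{lemma}\label{key}
Let $f$, $O$, $\delta$ be as in Proposition~\ref{two}, and let $\sigma\subset M$, $\sigma'\subset N$ be smoothly embedded closed $3$-simplices. There is a homeomorphism $f':M\to N$ such that $d(f,f')<\delta$, $f'=f$ outside a compact subset of $O$, and
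\begin{equation}\label{miss}
\sigma'\cap f'(\sigma\cap\Sing f')=\emptyset.
\end{equation}
\end{lemma}

\begin{proof}
Consider the compact set $K(f)=\sigma'\cap f(\sigma\cap\Sing f)$. Choose an open set $P\Subset O$ with $K(f)\subset f(P)$, so small that $\sigma\cap P$ lies in a smooth hypersurface $A$ of $P$, and $\sigma'\cap f(P)$ lies in a smooth hypersurface $B$ of $f(P)$. Let $D$ be a compact neighborhood of $K(f)$ in $B$.

By a \emph{perturbation} of $f$ we mean a homeomorphism $f'$ equal to $f$ outside a compact subset of $P$. We call it small if $d(f,f')$ is small and $\Sing f'$ lies in a small neighborhood of $\Sing f$. By compactness, $K(f')\subset D$ for all sufficiently small perturbations. Thus it suffices to find an arbitrarily small perturbation with
\begin{equation}\label{goal}
A\cap(f')^{-1}(D)\cap\Sing f'=\emptyset.
\end{equation}
We obtain it by finitely many successive perturbations, each arbitrarily small. The current map is always denoted by $f$, and we write $X=f(A)$ and $S=f(\Sing f)$. Note that $X$ is a hypersurface in $f(P)$, smooth outside $S$.

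\smallskip\noindent
{\bf Step 1. Making $X$ vertical.}
Take a smooth bicollar of $B$, with coordinates $(b,s)$. By Sard's theorem the function $s$ has arbitrarily small regular values $s_0$ on $X\setminus S$. Compose $f$ with a small, compactly supported diffeomorphism of $f(P)$ which equals $(b,s)\mapsto(b,s-s_0)$ on a fixed neighborhood of $D$. This does not change $\Sing f$, and makes $X\setminus S$ transverse to $B$ at the points of $D$.

Let $T$ be a small open neighborhood of $S$ and let $C=D\setminus T$. Near $C$ the hypersurface $X$ is smooth and transverse to $B$. Hence there is a smooth vector field which is transverse to $B$, and tangent to $X$ near $C$. Its flow defines a new smooth bicollar of $B$, in which $X$ is vertical near $C$. Compose $f$ with the homeomorphism $\gamma$ from Theorem~\ref{quinn}. This is a small perturbation, since $\gamma$ can be supported close to $\overline T$. Now \eqref{vertical} holds, with $D\subset B'$.

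\smallskip\noindent
{\bf Step 2. Making $X$ smooth near $D$.}
At the points of $Z\setminus S$ the hypersurface $X$ is smooth and contains the vertical segments. So it is transverse to $B$ there, and $Z\setminus S$ is smooth. Lemma~\ref{surface} gives a small isotopy $\beta_s$ of $B'$, supported close to $S$, such that $\beta_1(Z)$ is smooth near $D$. Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ near $0$, and supported in a very short interval. The formula
\begin{equation}\label{spread}
(b,s)\mapsto(\beta_{\chi(s)}(b),s)
\end{equation}
defines a small homeomorphism of $f(P)$, supported close to $S$. After composing $f$ with it, $X$ coincides near $D$ with the product of $\beta_1(Z)$ and an interval. The bicollar is smooth, so $X$ is now a smooth submanifold of $N$ near $D$.

\smallskip\noindent
{\bf Step 3. Making $f$ smooth.}
Choose an open neighborhood $A'$ of $A\cap f^{-1}(D)$ in $A$ such that $X'=f(A')$ is smooth, and a compact neighborhood $D'$ of $A\cap f^{-1}(D)$ in $A'$. The restriction $f:A'\to X'$ is a homeomorphism of smooth $3$-manifolds whose singular set lies in $\Sing f$. Apply Theorem~\ref{moise} to this restriction and to $D'$. Extend the resulting isotopy to a homeomorphism of $P$ as in \eqref{spread}, using a smooth bicollar $c$ of $A$, and precompose $f$ with it. This small perturbation does not change $X$ or $X'$, it preserves the inclusion $A\cap f^{-1}(D)\subset D'$, and it makes $f:A'\to X'$ a local diffeomorphism at the points of $D'$.

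It remains to correct $f$ in the normal direction. Let $T'$ be a small open neighborhood of $\Sing f$. Choose a smooth vector field transverse to $X'$, pointing to the side that corresponds under $f$ to the positive side of $c$, and equal to $(f\circ c)_*\partial_s$ near $f(D'\setminus T')$. Its flow gives a smooth bicollar $\tilde c$ of $X'$. Then
$$
c'(a,s)=f^{-1}\big(\tilde c(f(a),s)\big)
$$
is a bicollar of $A'$ which agrees with $c$ near $(D'\setminus T')\times\{0\}$. Apply Lemma~\ref{collar} in the open set $P\setminus(A\setminus A')$. We get a small homeomorphism $\alpha$, supported in $T'$ and fixing $A$, such that $f'=f\circ\alpha$ satisfies
$$
f'(c(a,s))=\tilde c(f(a),s)\quad\text{near }D'\times\{0\}.
$$
Hence $f'$ is a local diffeomorphism at the points of $D'$. Since $A\cap(f')^{-1}(D)\subset D'$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
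Take an open set $O'$ with $\Sing f\subset O'\Subset O$. Choose smooth triangulations of $M$ and $N$ so fine that every simplex meeting $\overline{O'}$, respectively $f(\overline{O'})$, has diameter less than $\delta$ and lies in $O$, respectively $f(O)$. Only these finitely many simplices are considered below.

Apply Lemma~\ref{key} successively to all pairs $(\sigma,\sigma')$ of $3$-simplices. By compactness, condition \eqref{miss} persists if $f'$ is replaced by a sufficiently close homeomorphism whose singular set lies sufficiently close to $\Sing f'$. At each application we therefore use a very small number in place of $\delta$, and a very small neighborhood of the current singular set, contained in $O'$, in place of $O$. We end with a homeomorphism $f'$, equal to $f$ outside a compact subset of $O'$, such that $d(f,f')<\delta$ and \eqref{miss} holds for all pairs.

Thus, if $x\in\Sing f'$, then $x$ lies in an open $4$-simplex of $M$ or $f'(x)$ lies in an open $4$-simplex of $N$. An open $4$-simplex is an increasing union of interiors of smoothly embedded closed balls. Since $\Sing f'$ is compact, we obtain $U$ and $V$ by choosing a sufficiently large ball in each of the open $4$-simplices.
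\end{proof}

\section{Proof of Theorem~\ref{approx}}\label{sapprox}

In Section~\ref{first} we construct a family of homeomorphisms satisfying (a), which depends on a sequence of parameters $t_k\in(0,1]$. All topological choices are made there, independently of the parameters. In Section~\ref{second} we choose the parameters so that (b) holds. We may assume that $\overline O$ is compact.

\subsection{The family of homeomorphisms}\label{first}
Put $f_0=f$, $O_0=O$, and fix a small $\delta_1>0$. Suppose that we have a homeomorphism $f_{k-1}$, a relatively compact open set $O_{k-1}\supset\Sing f_{k-1}$, and $\delta_k>0$. We make the following choices, in this order.

\smallskip\noindent
{\bf Step 1. The ball systems.}
Proposition~\ref{two}, applied to $f_{k-1}$, $O_{k-1}$, $\delta_k$, gives a homeomorphism $f_k$ and ball systems
$$
U_k\subset O_{k-1},\qquad V_k\subset f_{k-1}(O_{k-1})=f_k(O_{k-1}).
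$$
Choose an open set $O_k$ with
\begin{equation}\label{Ok}
\Sing f_k\subset O_k\Subset\inte U_k\cup f_k^{-1}(\inte V_k)\subset O_{k-1}.
\end{equation}

\noindent
{\bf Step 2. Smooth maps.}
By Whitney's approximation theorem there are smooth maps $g_k:M\to N$ and $h_k:N\to M$, within distance less than $\delta_k$ of $f_k$ and $f_k^{-1}$, which agree with them outside compact subsets of $O_k$ and $f_k(O_k)$ respectively. These maps need not be injective.

\smallskip\noindent
{\bf Step 3. Shrinking maps.}
Let $\theta_{k,t}$ and $\psi_{k,t}$ be the diffeomorphisms of $M$ and $N$ given by Lemma~\ref{shrink} for $U_k\subset O_{k-1}$ and $V_k\subset f_{k-1}(O_{k-1})$, with $\delta=\delta_k$. By Lemma~\ref{shrink}(b), the compositions
$$
\Theta_k=\theta_{1,t_1}\circ\dots\circ\theta_{k,t_k},\qquad
\Psi_k=\psi_{1,t_1}\circ\dots\circ\psi_{k,t_k}
$$
have a Lipschitz constant $L_k\ge1$ that does not depend on $t_1,\dots,t_k$.

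\smallskip\noindent
{\bf Step 4. The next scale.}
By \eqref{Ok} and compactness we can choose $0<\delta_{k+1}<2^{-k}\delta_1/L_k$ so that for every $x\in O_k$
\begin{equation}\label{alt}
\Ball(x,3\delta_{k+1})\subset U_k\quad\text{or}\quad\Ball(f_k(x),3\delta_{k+1})\subset V_k.
\end{equation}
This completes the inductive step.

\smallskip
Now let $(t_k)$ be any sequence in $(0,1]$, and write $\theta_k=\theta_{k,t_k}$, $\psi_k=\psi_{k,t_k}$. Since $\Theta_{k+1}=\Theta_k\circ\theta_{k+1}$ and $\Theta_{k+1}^{-1}=\theta_{k+1}^{-1}\circ\Theta_k^{-1}$, we have
$$
d(\Theta_{k+1},\Theta_k)\le(L_k+1)\delta_{k+1}\le2^{1-k}\delta_1.
$$
The same holds for $\Psi_k$, and $d(f_{k+1},f_k)<2^{-k}\delta_1$. A sequence of homeomorphisms which is Cauchy for $d$ converges to a homeomorphism, because the limit of the inverses is inverse to the limit (cf.\ \cite[Lemma~1.2]{GH}). Denote the three limits by $\Theta$, $\Psi$, $f_\infty$, and set
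$$
\Phi=\Psi\circ f_\infty\circ\Theta^{-1}.
$$
By \eqref{Ok}, this homeomorphism equals $f$ outside a compact subset of $O$. Moreover, $d(\Theta,\id)$, $d(\Psi,\id)$ and $d(f_\infty,f)$ do not exceed $4\delta_1$. As $f$ and $f^{-1}$ are uniformly continuous on $\overline O$ and $f(\overline O)$, condition (a) holds if $\delta_1$ is small enough.

\subsection{The choice of parameters}\label{second}
The smooth maps
$$
G_k=\Psi_k\circ g_k\circ\Theta_k^{-1},\qquad H_k=\Theta_k\circ h_k\circ\Psi_k^{-1}
$$
converge uniformly to $\Phi$ and $\Phi^{-1}$. Let $p_j=4-1/j$. To prove (b), it suffices to arrange that for each $j$ the integrals $\int_O|DG_k|^{p_j}$ and $\int_{f(O)}|DH_k|^{p_j}$ are bounded in $k$.

Let $3\le p<4$. Since $\Theta_k(O)=O$, \eqref{weight} gives $\int_O|DG_k|^p\le\int_Oe_k$, where
$$
e_k(x)=|D\Psi_k(g_k(x))|^p\,|Dg_k(x)|^p\,w_p(\Theta_k)(x).
$$
If $x\notin O_k$, then $g_{k+1}=g_k=f_k$ and $\theta_{k+1}=\id$ near $x$, while $\psi_{k+1}=\id$ near $f_k(x)$. Hence
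\begin{equation}\label{outside}
e_{k+1}=e_k\quad\text{outside }O_k.
\end{equation}

Let $x\in O_k$, and put $x'=\theta_{k+1}(x)$, $y'=\psi_{k+1}(g_{k+1}(x))$. The quantities
$$
|D\Psi_{k-1}|,\quad|D\psi_{k+1}|,\quad w_p(\Theta_{k-1}),\quad w_p(\theta_{k+1}),\quad\sup_O|Dg_{k+1}|,
$$
where $\Theta_0$ and $\Psi_0$ are identities, are bounded independently of \emph{all} the parameters, by Lemma~\ref{shrink}(b) and \eqref{weight}. Therefore
$$
e_{k+1}(x)\le C(k,p)\,|D\psi_k(y')|^p\,w_p(\theta_k)(x'),
$$
with $C(k,p)$ independent of the parameters. We have $\dist(x',x)<\delta_{k+1}$ and $\dist(y',f_k(x))<3\delta_{k+1}$. By \eqref{alt}, $x'\in U_k$ or $y'\in V_k$. So one of the last two factors is estimated by Lemma~\ref{shrink}(c), and the other by Lemma~\ref{shrink}(b). After enlarging the constant we obtain
\begin{equation}\label{inside}
e_{k+1}\le C(k,p)\,(t_k^{4-p}+t_k^p)\quad\text{in }O_k.
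\end{equation}

The inverse is treated symmetrically. We have $\int_{f(O)}|DH_k|^p\le\int_{f(O)}e_k^*$, where
$$
e_k^*(y)=|D\Theta_k(h_k(y))|^p\,|Dh_k(y)|^p\,w_p(\Psi_k)(y),
$$
and $e_{k+1}^*=e_k^*$ outside $f_k(O_k)$. If $y=f_k(x)$ with $x\in O_k$, then the points $\theta_{k+1}(h_{k+1}(y))$ and $\psi_{k+1}(y)$ lie within $3\delta_{k+1}$ of $x$ and $y$ respectively. By \eqref{alt}, $e_{k+1}^*$ satisfies the bound \eqref{inside} in $f_k(O_k)$, possibly with a larger constant.

Finally, choose $t_k$ so small that
$$
C(k,p)\,(t_k^{4-p}+t_k^p)\le1\quad\text{for }p=p_1,\dots,p_k.
$$
Fix $p=p_j$. By \eqref{outside}, \eqref{inside} and induction, $e_k\le\max\{e_j,1\}$ for all $k\ge j$. Likewise $e_k^*\le\max\{e_j^*,1\}$. The functions $e_j$ and $e_j^*$ are bounded on $O$ and $f(O)$, so the integrals in question are bounded in $k$. This proves Theorem~\ref{approx}.\qed

\section{Proof of Theorem~\ref{main}}\label{smain}

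We apply Theorem~\ref{approx} to a homeomorphism that moves a $2$-sphere into a region in which its homology class contains no smooth sphere. Such homeomorphisms were constructed by Gompf, and the use of Stein surfaces to detect them is also his \cite{GompfGenera,Gompf}. An additional argument is needed for $p=2$, because convergence in $W^{1,2}$ on a sphere is not uniform.

A \emph{Stein domain} is a regular sublevel set $\{\rho\le a\}$ of a strictly plurisubharmonic exhaustion of a complex surface. We use the following results.
\begin{itemize}
\item[(S1)] If $H\subset\mathbb C^2$ is a smoothly embedded compact $4$-dimensional handlebody with handles of index at most $2$, then a topological ambient isotopy takes $\inte H$ onto a Stein open set \cite[Theorem~1.1]{Gompf}.
\item[(S2)] An oriented manifold obtained from a Stein domain by attaching $0$- and $1$-handles is diffeomorphic to a Stein domain \cite{Eliashberg}.
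\item[(S3)] A smoothly embedded $2$-sphere in a Stein domain whose real homology class is nonzero has self-intersection number at most $-2$, see \cite{LM} and \cite[\S11.4]{GS}.
\end{itemize}

We regard $\R^4=\mathbb C^2$ as $S^4\setminus\{\infty\}$.

\begin{lemma}\label{complex}
Let $Y\subset\R^4$ be a Stein domain. There is a subcomplex $L\subset\R^4\setminus Y$ of a smooth triangulation of $S^4$, with $\dim L\le2$, such that
\begin{itemize}
\item[(a)] the map $H_2(Y;\R)\to H_2(S^4\setminus L;\R)$ is injective,
\item[(b)] every smoothly embedded $2$-sphere in $S^4\setminus L$ is zero in $H_2(S^4\setminus L;\R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Triangulate $S^4$ smoothly, with $Y$ as a subcomplex, and let $Y_1$ be the union of $Y$ and the $1$-skeleton. Let $L$ be the union of the simplices of the barycentric subdivision that miss $Y_1$. The vertices of $L$ are barycenters of simplices of dimensions $2$, $3$ and $4$, so $\dim L\le2$. After moving the triangulation by a diffeomorphism supported near $\infty$, we have $\infty\notin L$.

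The set $S^4\setminus L$ is an open regular neighborhood of $Y_1$. It deformation retracts onto $Y_1$, which gives (a). Every compact subset of it lies in the interior of a smooth regular neighborhood $Y'\subset S^4\setminus L$ of $Y_1$, see \cite{Hirsch}. This $Y'$ is obtained from $Y$ by attaching $0$- and $1$-handles. Since all self-intersection numbers in $S^4$ vanish, (b) follows from (S2) and (S3).
\end{proof}

\begin{lemma}\label{nosphere}
Let $Y\subset\R^4$ be a Stein domain and let $\varphi:S^2\to Y$ be a continuous map of class $W^{1,2}$ which is nonzero in $H_2(Y;\R)$. Then no sequence of smooth embeddings $\varphi_k:S^2\to\R^4$ converges to $\varphi$ uniformly, and none converges to $\varphi$ in $W^{1,2}$.
\end{lemma}

\begin{proof}
Let $L$ be as in Lemma~\ref{complex}. By (a) and Alexander duality, there is a simplicial $1$-cycle $\gamma$ in $L$ with linking number $\lk(\varphi,\gamma)\neq0$. By (b), every smoothly embedded sphere that misses $L$ has linking number zero with $\gamma$. This excludes uniform convergence.

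Suppose that $\varphi_k\to\varphi$ in $W^{1,2}$. Let $\eta=\frac13\dist(Y,L)$ and $\Ball=\Ball(0,\eta)\subset\R^4$. The function
$$
\ell_k(v)=\lk(\varphi_k+v,\gamma)
$$
is defined for a.e.\ $v\in\Ball$. We compute its limit in two ways.

The measure of $E_k=\{x:|\varphi_k(x)-\varphi(x)|>\eta\}$ tends to zero, and the convergence is strong, so $\int_{E_k}|D\varphi_k|^2\to0$. If $v\in\Ball$ and $\varphi_k(x)+v\in L$, then $x\in E_k$. Hence $v$ lies in the image of $E_k\times L$ under $(x,z)\mapsto z-\varphi_k(x)$. By the area formula, this image has measure at most $\Hd^2(L)\int_{E_k}|D\varphi_k|^2$. For all other $v\in\Ball$ the sphere $\varphi_k+v$ misses $L$, so $\ell_k(v)=0$. Thus $\ell_k\to0$ in measure.

On the other hand, the Gauss formula says that $\ell_k=I(\varphi_k)$ a.e., where
$$
I(\psi)(v)=c\int_{S^2}\int_\gamma\det\big(K(\psi(x)+v-z),\partial_1\psi(x),\partial_2\psi(x),dz\big)\,dx.
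$$
Here $K(\xi)=\xi/|\xi|^4$, $c$ is a constant, and the derivatives are taken in a positive orthonormal frame. The kernel is locally integrable, and $\xi\mapsto K(\xi+\cdot)$ is a bounded continuous map from $\R^4$ to $L^1(\Ball)$. Convergence of $\psi$ in $W^{1,2}$ implies convergence of $\psi$ in measure and of $\partial_1\psi\wedge\partial_2\psi$ in $L^1$. By dominated convergence, $I:W^{1,2}(S^2,\R^4)\to L^1(\Ball)$ is continuous. Approximating $\varphi$ by smooth maps, simultaneously uniformly and in $W^{1,2}$, we see that $I(\varphi)$ is the constant $\lk(\varphi,\gamma)$. Hence $\ell_k$ converges in $L^1(\Ball)$ to a nonzero constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H=S^2\times\{y\in\R^2:|y|\le2\}$ be a closed tubular neighborhood of a round $2$-sphere in $\R^4$. It is a handlebody with one $0$-handle and one $2$-handle. By (S1) there is a homeomorphism $f$ of $\R^4$, isotopic to the identity, such that $f(\inte H)$ is Stein. By the isotopy extension theorem \cite{EK} we may take $f$ compactly supported. After a dilation and a translation, $H$ and the support of $f$ lie in $\inte Q$.

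Let $H'=S^2\times\{|y|\le1\}$, and choose a Stein domain $Y\subset f(\inte H)$ with $f(H')\subset\inte Y$. For $|y|\le1$, the sphere $f(\cdot,y)$ generates $H_2(f(\inte H);\R)=\R$, so it is nonzero in $H_2(Y;\R)$.

Let $\Phi$ be given by Theorem~\ref{approx}, with $O=\inte Q$ and $\eps<\dist(f(H'),\partial Y)$. Then (a) and (b) hold. For $|y|\le1$ the map $\Phi(\cdot,y)$ is homotopic to $f(\cdot,y)$ in $Y$. Hence it satisfies the assumptions of Lemma~\ref{nosphere} for almost every such $y$.

Suppose that diffeomorphisms $\Phi_k$ converge to $\Phi$ in $W^{1,2}(H')$. By Fubini's theorem, along a subsequence $\Phi_k(\cdot,y)\to\Phi(\cdot,y)$ in $W^{1,2}(S^2)$ for a.e.\ $y$. This contradicts Lemma~\ref{nosphere}.

Suppose next that $p>2$, that diffeomorphisms $\Phi_k$ converge to $\Phi$ in $L^1(H')$, and that $\int_{H'}|D\Phi_k|^p$ is bounded along a subsequence. By Fubini's theorem and Fatou's lemma, for a.e.\ $y$ some subsequence of $\Phi_k(\cdot,y)$ is bounded in $W^{1,p}(S^2)$ and converges to $\Phi(\cdot,y)$ in $L^1$. By Morrey's embedding it converges uniformly, which again contradicts Lemma~\ref{nosphere}.

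This proves (c) and (d) for diffeomorphisms. The piecewise affine case follows, because by Campbell, D'Onofrio and V\'itek \cite{CDV} a piecewise affine homeomorphism in $\R^4$ can be approximated in $W^{1,p}$, on a neighborhood of $H'$, by diffeomorphisms.
\end{proof}

\section{Proof of Theorem~\ref{rigid} and Corollary~\ref{cork}}\label{srigid}

It is well known that a smooth essential sphere with trivial normal bundle forces Donaldson invariants to vanish. We show that the topological spheres which arise as fibers of a $W^{1,4}$ map have the same effect. Looking at generic fibers is also the idea of \cite{SS}. Sard's theorem, used there, is replaced here by the coarea formula.

We measure the curvature $F$ of a connection on an $SO(3)$-bundle by $|F|_g=\sup|F(v,v')|$, the supremum being over $g$-orthonormal pairs, with a fixed bi-invariant metric on $SO(3)$. The area of a Lipschitz map $S^2\to\R^m$ is the integral of its Jacobian. The next lemma belongs to the classical theory of Lebesgue area, and is proved in the Appendix.

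\begin{lemma}\label{area}
Let $\iota:S^2\to\R^m$ be a topological embedding whose image $\Sigma$ has $\Hd^2(\Sigma)<\infty$. In every neighborhood of $\Sigma$, the map $\iota$ is homotopic to a Lipschitz map of area at most $m^2\Hd^2(\Sigma)$.
\end{lemma}

\begin{lemma}\label{flux}
There is an absolute constant $c_1>0$ with the following property. Let $E$ be an $SO(3)$-bundle over a closed Riemannian $4$-manifold $(M,g)$, and let $\Sigma\subset M$ be homeomorphic to $S^2$, with $\Hd_g^2(\Sigma)<\infty$ and $\langle w_2(E),[\Sigma]\rangle\ne0$. Then the curvature of every smooth connection on $E$ satisfies
$$
\int_\Sigma|F|_g\,d\Hd^2_g\ge c_1.
$$
\end{lemma}

\begin{proof}
First let $\varphi:S^2\to M$ be a smooth map with $\varphi^*E$ nontrivial. Parallel transport from pole to pole along the meridians defines a noncontractible loop in $SO(3)$. By the formula for the variation of parallel transport, its length is at most $\int_{S^2}|\varphi^*F|$. Hence
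\begin{equation}\label{hol}
\int_{S^2}|\varphi^*F|\ge c_0,
\end{equation}
where $c_0>0$ is the length of the shortest noncontractible loop in $SO(3)$.

Take a smooth function $\rho>|F|_g$ and put $g'=\rho g$, so that $|F|_{g'}<1$. By Nash's theorem $(M,g')$ embeds isometrically in $\R^m$, with $m$ an absolute constant. On a thin tubular neighborhood of $M$, the derivative of the nearest point projection has norm at most $2$. Apply Lemma~\ref{area} in this neighborhood, approximate the Lipschitz map by smooth maps uniformly and in $W^{1,2}$, and project to $M$. The resulting maps are homotopic to a parametrization of $\Sigma$, so \eqref{hol} shows that their $g'$-area is at least $c_0$. Therefore
$$
c_0\le4m^2\,\Hd^2_{g'}(\Sigma)=4m^2\int_\Sigma\rho\,d\Hd_g^2.
$$
It remains to let $\rho\to|F|_g$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Both manifolds are smooth and simply connected, with odd intersection form and $(b^+,b^-)=(3,20)$. They are homeomorphic by \cite{Freedman}. Suppose that $\Phi:M\to N$ is a homeomorphism of class $W^{1,4}$.

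\smallskip\noindent
{\bf Step 1. Connections of bounded energy.}
On the $K3$ surface there is an $SO(3)$-bundle with $w_2\ne0$ and $p_1=-6$ whose Donaldson invariant, of degree zero, equals $\pm1$; see \cite{Kronheimer} and \cite[\S9.1]{DK}. Let $E$ be its pullback to the blow-up $M$. By the blow-up formula \cite{FS}, the invariant of $E$ is also $\pm1$. Hence $E$ carries an anti-self-dual connection for every generic metric, and its Yang--Mills energy is determined by $p_1$.

Any smooth metric $g$ satisfies $\frac12g\le\tilde g\le2g$ for some generic metric $\tilde g$. Consequently there is $\Lambda<\infty$ such that for \emph{every} smooth metric $g$ on $M$ some smooth connection on $E$ satisfies
\begin{equation}\label{YM}
\int_M|F|_g^2\,dV_g\le\Lambda.
\end{equation}
This is all we need from gauge theory.

\smallskip\noindent
{\bf Step 2. A family of spheres.}
The class $w_2(E)$ is nonzero and vanishes on the exceptional sphere, so it differs from $w_2(M)$. Stiefel--Whitney classes are homotopy invariants. Thus $w=(\Phi^{-1})^*w_2(E)$ is neither $0$ nor $w_2(N)$.

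Let $a_1,a_2,a_3,b_1,\dots,b_{20}$ be the classes of projective lines in the summands of $N$, with $a_i^2=1$ and $b_j^2=-1$. The class $w_2(N)$ equals $1$ on each of them, so $w$ is not constant on this basis. Hence $\langle w,a_i+b_j\rangle\ne0$ for some $i,j$. The connected sum of the two lines is a smooth sphere of self-intersection zero. It has a tubular neighborhood $S^2\times\overline{\mathbb D}$, where $\mathbb D$ is the open unit disc.

Let $G=\Phi^{-1}(S^2\times\mathbb D)$, and let $u:G\to\mathbb D$ be the second component of $\Phi$. Then $u$ is continuous, $u\in W^{1,4}(G)$, and every fiber $u^{-1}(y)$ is a topological sphere on which $w_2(E)$ is nonzero.

The coarea formula holds for continuous maps into $\R^2$ of class $W^{1,p}$, $p>2$, by Mal\'y, Swanson and Ziemer \cite[Theorem~1.1]{MSZ}. It passes to Riemannian manifolds through almost isometric charts. In particular, almost every fiber of $u$ has finite $\Hd^2$-measure. For any smooth metric $g$ and a connection satisfying \eqref{YM}, Lemma~\ref{flux} now yields
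\begin{equation}\label{lower}
\begin{split}
\pi c_1&\le\int_{\mathbb D}\int_{u^{-1}(y)}|F|_g\,d\Hd_g^2\,dy
\le\int_G|F|_g|Du|_g^2\,dV_g\\
&\le\Lambda^{1/2}\Big(\int_G|Du|_g^4\,dV_g\Big)^{1/2}.
\end{split}
\end{equation}

\noindent
{\bf Step 3. Collapsing the fibers.}
Fix a smooth metric $g_0$ and $0<\eta<1$. At almost every point of $G$ the kernel of $Du$ has dimension at least $2$. Choose a measurable field $\Pi$ of $g_0$-orthogonal projections onto $2$-planes contained in $\ker Du$, and put
$$
g_\eta(v,v)=|v-\Pi v|_{g_0}^2+\eta^2|\Pi v|_{g_0}^2\quad\text{in }G,\qquad g_\eta=g_0\quad\text{in }M\setminus G.
$$
In $G$ we have $|Du|_{g_\eta}=|Du|_{g_0}$ and $dV_{g_\eta}=\eta^2dV_{g_0}$. Mollification in local $g_0$-orthonormal frames gives smooth metrics, lying between $\eta^2g_0$ and $g_0$, which converge to $g_\eta$ a.e. Since $Du\in L^4$, we may pass to the limit in \eqref{lower} by dominated convergence. We obtain
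$$
\pi^2c_1^2\le\Lambda\,\eta^2\int_G|Du|_{g_0}^4\,dV_{g_0},
$$
which is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cork}]
The manifolds $M$ and $N$ of Theorem~\ref{rigid} are $h$-cobordant by Wall's theorem. We use the cork theorem of \cite{CFHS,Matveyev}, in the form given in \cite[Theorem and Addenda (C), (D)]{Kirby}. It provides a compact contractible submanifold $W\subset M$, with $W\times[0,1]$ diffeomorphic to the $5$-ball, and an involution $\tau$ of $\partial W$, such that $N$ is diffeomorphic to $(M\setminus\inte W)\cup_\tau W$. In particular $W$ embeds smoothly in $S^4$, and so we may write $W=\overline\Omega\subset\R^4$.

By Freedman's theory, $\tau$ extends to a homeomorphism of $W$, see \cite[\S11.1]{FQ}. Adding a collar, we may assume that the extension is a diffeomorphism near $\partial W$. Theorem~\ref{approx}, applied in $\Omega$, gives an extension which belongs to $W^{1,p}$ for all $p<4$.

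An extension of class $W^{1,4}$, glued with the identity of $M\setminus\inte W$, would give a homeomorphism $M\to N$ of class $W^{1,4}$. This is excluded by Theorem~\ref{rigid}.
\end{proof}

\section{Appendix}

Here we prove Lemmas~\ref{collar}, \ref{surface} and \ref{area}. The methods are classical: an exterior collar in the first case, and the Federer--Fleming projection \cite{Federer} with Rad\'o's lemma on local degrees \cite{RR} in the last.

\begin{proof}[Proof of Lemma~\ref{collar}]
Cut $P$ along $A$ and treat the two sides in the same way. Thus we assume that $A=\partial P$ and that $c,c'$ are defined for $s\ge0$. Let $A_0$ be the open set of those $a\in A$ for which $c=c'$ near $(a,0)$. Choose an open set $W_0$ with $D\setminus A_0\subset W_0\Subset W$. Let $r\ge0$ be a very small continuous function on $A$, positive on $D$, with compact support in $A_0\cup(A\cap W_0)$.

Attach to $P$ the exterior collar $\{(a,s):-r(a)\le s\le0\}$, call the result $P_r$, and put $c(a,s)=c'(a,s)=(a,s)$ for $s\le0$. Define a homeomorphism $\pi_c:P\to P_r$ by
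$$
\pi_c(c(a,s))=c(a,2s-r(a))\quad\text{for }0\le s\le r(a),
$$
and by the identity elsewhere. Define $\pi_{c'}$ likewise, and let $\alpha=\pi_{c'}^{-1}\circ\pi_c$. Then $\alpha(c(a,s))=c'(a,s)$ for $0\le s\le r(a)/2$.

The map $\alpha$ moves a point along at most two short fibers, so it is small. If $r$ is small enough, then $c(a,s)=c'(a,s)$ whenever $a\notin W_0$ and $s\le r(a)$. Hence $\pi_c$ and $\pi_{c'}$ differ only on short fibers over $W_0$, and $\alpha$ is compactly supported in $W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{surface}]
We may assume that $W$ is open. Take a compact neighborhood $D_1$ of $D$ with $D_1\cap S\subset W$, and put $K=Z\cap D_1$. The compact set $K\setminus W$ lies in the smooth part of $Z$. By the relative smoothing theorem for surfaces (see \cite{Hatcher}), $Z$ has a smooth structure which agrees with the induced one near $K\setminus W$. By \cite{Brown}, $Z$ has a bicollar $c$. Applying Lemma~\ref{collar} in $P\setminus S$, we may assume that $c$ agrees with a smooth bicollar near $(K\setminus W)\times\{0\}$.

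Now $c$ is a homeomorphism between smooth $3$-manifolds. Theorem~\ref{moise} gives a small isotopy $\alpha_s$, compactly supported in $c^{-1}(W)$, such that $c\circ\alpha_1$ is a local diffeomorphism at the points of $K\times\{0\}$. Put $\beta_s=c\circ\alpha_s\circ c^{-1}$, extended by the identity. Then $\beta_1(Z)$ is smooth near $\beta_1(K)$. If the isotopy is small, this set contains $\beta_1(Z)\cap D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{area}]
We begin with Rad\'o's lemma: if $\varphi:S^2\to\mathbb C$ is continuous, then only countably many points are isolated in their fibers and have local degree $q$ with $|q|\ge2$.

Indeed, to such a point $x$ assign a closed disc $\Delta$ from a countable base, with $x\in\inte\Delta$ and $\Delta\cap\varphi^{-1}(\varphi(x))=\{x\}$. On $\Delta$ the function $\varphi-\varphi(x)$ has a continuous root of order $|q|$. This root winds once along $\partial\Delta$, so its image covers a neighborhood of $0$. Therefore every value close to $\varphi(x)$, and different from it, is taken at least twice in $\Delta$. It follows that the points assigned to a given $\Delta$ form a discrete set, which proves the claim.

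Fix a small $\delta>0$. Given $a\in[0,\delta)^m$, call a coordinate $x_i$ of $x\in\R^m$ \emph{central} if $x_i\in a_i+\delta\Z$. Let $\Gamma$ be the set of points of $\Sigma$ with at least two central coordinates. For each coordinate projection $\pi_{ij}:\R^m\to\R^2$ we have, by \cite[2.10.11]{Federer},
$$
\int_{\R^2}\#\big(\Sigma\cap\pi_{ij}^{-1}(z)\big)\,dz\le\Hd^2(\Sigma).
$$
So the mean of $\#\Gamma$ over $a$ is at most $\binom m2\delta^{-2}\Hd^2(\Sigma)$. The projections of $\Sigma$ onto $\R^3$ are null sets. Together with Rad\'o's lemma, this allows us to choose $a$ so that
\begin{itemize}
\item $\#\Gamma\le m^2\delta^{-2}\Hd^2(\Sigma)$,
\item no point of $\Sigma$ has three central coordinates,
\item if $\iota(x)\in\Gamma$ has central coordinates $i,j$, then the local degree of $\pi_{ij}\circ\iota$ at $x$ is $0$ or $\pm1$.
\end{itemize}

By compactness there is $0<\eta<\delta/2$ such that no point of $\Sigma$ has three coordinates within distance $\eta$ of central values. Let $r_i(s)$ be the point of $a_i+\delta/2+\delta\Z$ nearest to $s$ when $\dist(s,a_i+\delta\Z)\ge\eta$, and interpolate affinely on the remaining intervals. Put $R(x)=(r_1(x_1),\dots,r_m(x_m))$ and $\psi=R\circ\iota$. Then $|\psi-\iota|\le\delta\sqrt m$, and $\psi$ maps $S^2$ into the $2$-skeleton of a cubical grid of side $\delta$. The points mapped to centers of squares are exactly those of $\iota^{-1}(\Gamma)$, and the local degree of $\psi$ at each of them is $0$ or $\pm1$.

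Surround these points by small disjoint round discs, each mapped into one open square. The image of the complement of the discs stays away from the centers. After composing $\psi$ with a radial expansion from the center of each square, this complement is mapped into the $1$-skeleton. Each disc is mapped into a closed square, and its boundary winds at most once around the boundary of the square.

By a homotopy in the $1$-skeleton, we can make $\psi$ Lipschitz on the complement of the discs, and on each boundary circle either constant or a constant speed parametrization of the boundary of the square. Squares are convex, so on each disc we may replace $\psi$ by the cone over its boundary values. The resulting Lipschitz map has area at most $\delta^2\,\#\Gamma\le m^2\Hd^2(\Sigma)$. All the homotopies take place within distance $3\delta\sqrt m$ of $\Sigma$.
\end{proof}

\end{document}
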